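\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ddb}{i\partial\bar\partial}

\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Per}{Per}
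\DeclareMathOperator{\tr}{tr}

\title{Ergodicity of period and holonomy foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the absolute period foliation of $k$-tuples of holomorphic $1$-forms is ergodic, over any Hodge generic subvariety of $\cA_g$. In particular, the foliation of pairs of holomorphic $1$-forms over $\cM_g$ is ergodic for all $g \geq 3$. We also prove that Veech's foliation of the moduli space of flat cone surfaces is ergodic, in every positive genus and for all cone angles. Both results come from a regularity theorem for measurable functions that are constant along the kernel of a closed semipositive $(1,1)$-form.
\end{abstract}

\maketitle

\section{Introduction}

Many moduli spaces are foliated by the level sets of a cohomological invariant. In this paper we prove ergodicity for two kinds of such foliations, one defined by periods of holomorphic $1$-forms and the other by holonomy of flat metrics. A foliation is {\em ergodic} if every measurable union of leaves is null or conull for the Lebesgue measure class.

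We start with periods. Let $S$ be a smooth connected quasi-projective variety carrying a family of principally polarized abelian varieties $A_x$ of dimension $g$, such that the classifying map $S \to \cA_g$ is generically finite. A point $x \in S$ is {\em Hodge generic} if the Mumford--Tate group of $A_x$ is $\GSp_{2g}$, and $S$ is Hodge generic if it contains such a point. This holds whenever the monodromy is Zariski dense in $\Sp_{2g}$. For $1 \leq k \leq g$, let $\Fr_k(S)$ be the space of tuples $(x,\al_1,\dots,\al_k)$, where $\al_1,\dots,\al_k \in H^{1,0}(A_x)$ are orthonormal for the Hodge inner product. Two tuples lie in the same leaf of the {\em absolute period foliation} if they are joined by a path along which the periods of every $\al_j$ are constant.

When $S = \cM_g$ and $k = 1$, this is the absolute period foliation of the space of unit area holomorphic $1$-forms, which is known to be ergodic \cite{McM}, \cite{CDF}, \cite{Ham}. Beyond low genus, the proofs rely on the flat geometry of a single $1$-form on a curve. That geometry is not available for a tuple of forms, or over a general subvariety of $\cA_g$. Our first result settles the general case: the foliation is ergodic as soon as its generic leaf has positive dimension.

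\begin{thm} \label{thm:periods}
Suppose $S$ is Hodge generic. If
\[
\dim S > kg - \frac{k(k-1)}{2},
\]
then the absolute period foliation of $\Fr_k(S)$ is ergodic. Otherwise, almost every leaf is a point.
\end{thm}

For example, the foliation of unit norm $1$-forms is ergodic over every Hodge generic subvariety of $\cA_g$ of dimension greater than $g$. Taking $S$ to be a level cover of $\cM_g$ gives a complete answer for curves.

\begin{cor} \label{cor:pairs}
For $g \geq 3$, the absolute period foliation of the space of orthonormal pairs of holomorphic $1$-forms on curves of genus $g$ is ergodic. For $3 \leq k \leq g$, almost every leaf of the foliation of $k$-tuples is a point.
\end{cor}

We turn to holonomy. Fix $g \geq 1$ and real numbers $a_1,\dots,a_n > -1$ with sum $2g-2$. Each pointed curve $(X,p_1,\dots,p_n) \in \cM_{g,n}$ carries a conformal flat metric with cone angle $2\pi(1+a_j)$ at $p_j$, unique up to scale \cite{Tro}. Its linear holonomy is a character
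\[
H_1(X \setminus \{p_1,\dots,p_n\};\Z) \to U(1) .
\]
Locally on $\cM_{g,n}$, these characters range in a real torus of dimension $2g$. Veech \cite{Vee} proved that the holonomy map is a real-analytic submersion away from the locus of trivial holonomy, and that its level sets there are complex submanifolds of dimension $2g-3+n$. They form {\em Veech's foliation}. The locus of trivial holonomy is empty unless all of the $a_j$ are integers.

\begin{thm} \label{thm:veech}
For all $g \geq 1$ and all $(a_1,\dots,a_n) \neq (0,\dots,0)$ as above, Veech's foliation of $\cM_{g,n}$ is ergodic.
\end{thm}

The usual route to results of this kind is to show that the fibers of a period map are connected, and then to study the monodromy action on the space of periods. We do not prove any connectedness statement. Instead, we realize both foliations as kernels of closed semipositive $(1,1)$-forms, and we prove a general theorem about such kernels.

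Let $(M,\om)$ be a complete K\"ahler manifold of dimension $m$. Let $\beta$ be a smooth closed semipositive $(1,1)$-form on $M$ whose maximal rank $q$ satisfies $0 < q < m$, and let $M_0$ be the open set where the rank is $q$. The kernel of $\beta$ defines a foliation $\cF$ of $M_0$ with complex leaves. In general $\cF$ is not holomorphic, because the complex structure on its normal bundle need not be preserved by holonomy. A function or form on $M_0$ is {\em basic} if, in every foliation box, it agrees almost everywhere with a pullback from the transversal. Set
\[
\mu = \beta^q \wedge \om^{m-q},
\]
and let $\cI \subset L^2(M_0,\mu)$ be the closed subspace of real basic functions. We write $J$ for the complex structure of $M$ and $d^c u = -du \circ J$.

\begin{thm} \label{thm:kernel}
The functions $u \in \cI \cap W^{1,2}_{\rm loc}(M_0)$ for which $d^c u$ is basic form a dense subspace of $\cI$.
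\end{thm}

Here is an outline of the paper. If $u$ and $d^c u$ are both basic, then $du$ annihilates every normal direction in which the transverse complex structure varies along a leaf. In our two settings, that variation is a variation of Hodge structure, and ergodicity reduces to showing that it is large enough. We do this for periods in Section \ref{sec:periods}, using the Ax--Schanuel theorem, and for holonomy in Section \ref{sec:veech}, using a dimension count. Section \ref{sec:background} collects the facts from K\"ahler geometry that we need. In Section \ref{sec:kernel} we prove Theorem \ref{thm:kernel}. We smooth a basic function with the resolvent of the Laplacian of $\beta + \eps\om$, and let $\eps \to 0$. These metrics degenerate, but on a K\"ahler manifold the Laplacian controls the whole complex Hessian in $L^2$, with no curvature term. This estimate survives in the limit and forces $d^c u$ to be basic. \\

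\paragraph{\bf Notes and references.} For $S = \cM_g$ and $k = 1$, ergodicity is due to McMullen \cite{McM} when $g = 2,3$, and to Calsamiglia--Deroin--Francaviglia \cite{CDF} and Hamenst\"adt \cite{Ham} in general. When $S$ dominates $\cA_g$, the foliation is homogeneous and Theorem \ref{thm:periods} follows from Moore's theorem, as in \cite{McM}. For strata of $1$-forms with prescribed zeros, which we do not treat, see \cite{CW} and \cite{Win}. Periods of pairs and triples of holomorphic $1$-forms were studied by D\'eev \cite{Dee}. Veech's foliation in genus one was described explicitly by Ghazouani--Pirio \cite{GP}. To our knowledge, ergodicity was not known for pairs when $g \geq 4$, or for Veech's foliation when $g \geq 2$.

Kernel foliations of closed $(1,1)$-forms, and their failure to be holomorphic, were studied by Bedford--Kalka \cite{BK}. The form we use in Section \ref{sec:veech} is built from the Betti form of Mok \cite{Mok}; see also \cite{CGHX}. The use of Ax--Schanuel to find the generic rank of a real period map comes from Andr\'e--Corvaja--Zannier \cite{ACZ} and Gao \cite{Gao}. Rescaling a metric along a foliation is the method of adiabatic limits; see \cite{AK} for the case of Riemannian foliations.

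\section{Absolute period foliations} \label{sec:periods}

In this section, we deduce Theorem \ref{thm:periods} from Theorem \ref{thm:kernel}. Set
\[
s = \dim S, \qquad c_j = jg - \frac{j(j-1)}{2} .
\]
Then $c_1 < \cdots < c_g = \dim \cA_g$. We may replace $S$ with a Zariski open subset, so we assume that the period map from the universal cover $\wt{S}$ to the Siegel space $\mathfrak{H}_g$ is an immersion. The points of $S$ that are not Hodge generic lie in a countable union of proper analytic subsets, so they form a null set.

Over $\wt{S}$, identify the groups $H^1(A_x;\R)$ with a fixed symplectic vector space $(H_\R,\sigma)$. Let $H = H_\R \otimes \C$ and $E_x = H^{1,0}(A_x) \subset H$. The Hodge inner product on $E_x$ is $h(\al,\al') = i\sigma(\al,\ol{\al'})$. Let $I_x$ be the operator on $H$ equal to $-i$ on $E_x$ and to $i$ on $\ol{E}_x$. It is real, and $\sigma(I_x w,w') = -\sigma(w,I_x w')$. \\

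\paragraph{\bf Dimensions of leaves.} We use the following case of the Ax--Schanuel theorem, Theorem 1.1 in \cite{MPT}. Let $D \subset \mathfrak{H}_g$ and $Y \subset \cA_g$ be irreducible algebraic subvarieties, and let $U$ be an irreducible component of the intersection of $D$ with the preimage of $Y$. If
\[
\dim U > \dim D + \dim Y - \dim \cA_g,
\]
then the image of $U$ lies in a proper weakly special subvariety of $\cA_g$. Since the adjoint group of $\GSp_{2g}$ is simple, a proper weakly special subvariety of positive dimension contains no Hodge generic point.

\begin{lem} \label{lem:dim}
Let $x \in \wt{S}$ be Hodge generic, and let $P \subset E_x$ be a subspace of dimension $j \geq 1$. The analytic set $\{y \in \wt{S} : P \subset E_y\}$ has dimension at most $\max(0,s-c_j)$ at $x$.
\end{lem}

\begin{proof}
The points of $\mathfrak{H}_g$ whose $(1,0)$-part contains $P$ form an algebraic subvariety $D \cong \mathfrak{H}_{g-j}$, of codimension $c_j$. Apply the statement above to $D$ and the Zariski closure of the image of $S$.
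\end{proof}

The leaf through $(x,\al_1,\dots,\al_k)$ is locally identified with the set in Lemma \ref{lem:dim}, where $P$ is the span of the $\al_j$. This proves Theorem \ref{thm:periods} when $s \leq c_k$. From now on we assume $s > c_k$, and in particular $k < g$.

Let $\Omega \subset E^{\oplus k}$ be the bundle over $S$ of linearly independent $k$-tuples. It will be convenient to record the conjugates $v_j = \ol{\al}_j$. Define
\[
Z = \left\{ v \in H^k \; : \; \sigma(v_i,v_j) = 0 \text{ for all } i,j, \text{ and } G(v) \text{ is positive definite} \right\},
\]
where $G(v)$ is the Gram matrix $(h(\ol{v}_i,\ol{v}_j))$. This is a complex manifold of dimension $kg + c_k$. On the pullback of $\Omega$ to $\wt{S}$ we have the map
\[
\Per(x,\al_1,\dots,\al_k) = (\ol{\al}_1,\dots,\ol{\al}_k) \in Z .
\]
It is antiholomorphic. By Lemma \ref{lem:dim}, its fibers have dimension at most $s - c_k = \dim \Omega - \dim Z$ at Hodge generic points. Hence $\Per$ is a submersion outside a proper analytic subset. Let $\Omega_0 \subset \Omega$ be the set where it is a submersion. Then $\Omega_0$ is open, connected, conull, and invariant under $\GL(k,\C)$. \\

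\paragraph{\bf A second complex structure.} Identify $\ol{E}$ with the algebraic vector bundle $N = H/E$, equipped with the Hodge metric. Let
\[
\pi : M = \PP(N^{\oplus k} \oplus \cO) \to S
\]
be the bundle of lines, and let $\beta$ be the curvature form of $\cO(1)$. The map $\al \mapsto [\ol{\al} : 1]$ is a diffeomorphism from $\Omega$ onto an open conull subset of $M$, and we regard $\Omega$ as a subset of $M$. In the rest of this section, $J$ is the complex structure of $M$, which differs from the one on $E^{\oplus k}$.

\begin{lem} \label{lem:form}
The form $\beta$ is closed and semipositive, and there is a complete K\"ahler form $\om \geq \beta$ on $M$ of finite volume. At a point of $\Omega$ above $x$, we have
\begin{equation} \label{eq:per}
\ker \beta = \ker d\Per, \qquad d\Per \circ J = I_x \circ d\Per .
\end{equation}
\end{lem}

\begin{proof}
On sections of $\ol{E}$, the flat connection splits as $\nabla = D + \ol{\theta}$. Here $D$ is the Chern connection of $N$, and $\ol{\theta} : \ol{E} \to E$ is the $(0,1)$-form conjugate to the derivative $\theta$ of the period map. The tautological tuple $v$ is a holomorphic section of $\pi^* N^{\oplus k}$ over $\Omega$. Thus, in
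\[
d\Per = \nabla v = Dv + \ol{\theta} v,
\]
the first term is a $(1,0)$-form with values in $\ol{E}^{\oplus k}$ and the second is a $(0,1)$-form with values in $E^{\oplus k}$. This gives the second identity in \eqref{eq:per}.

The connection $D$ splits $TM$ into vertical and horizontal parts, and $\beta$ is block diagonal for this splitting. The vertical block is the Fubini--Study form. By Griffiths' curvature formula for Hodge bundles (see Section 7 in \cite{Sch}), the horizontal block at $[v:t]$ is the Hermitian form
\[
\xi \mapsto \frac{|\ol{\theta}(\ol{\xi}) v|^2}{|v|^2 + |t|^2}, \qquad \xi \in T^{1,0}S .
\]
So $\beta$ is semipositive, and on $\Omega$ its kernel is defined by $Dv = 0$ and $\ol{\theta} v = 0$. This gives the first identity in \eqref{eq:per}.

Let $\om_S$ be a K\"ahler form of Poincar\'e type on $S$, as in Section \ref{sec:background}, and let $\om = \beta + \pi^*\om_S$. This form is K\"ahler, and it is complete because $\pi$ is proper. Since $|\theta|$ is bounded with respect to $\om_S$, the horizontal block of $\om$ is at most a constant multiple of $\pi^*\om_S$. Integrating over the fibers shows that the volume is finite.
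\end{proof}

Since $\Omega_0$ is dense in $M$, the maximal rank of $\beta$ is $q = \dim Z < \dim M$, and $M_0 \cap \Omega = \Omega_0$. Moreover, $\Omega_0$ is a union of leaves of $\cF$. Indeed, along a path in a leaf starting in $\Omega_0$ the tuple $v$ is constant, so it stays finite and linearly independent.

For $v \in Z$, let $W_v \subset H$ be the $\sigma$-orthogonal complement of the span of $v_1,\ol{v}_1,\dots,v_k,\ol{v}_k$. This is a nonzero symplectic subspace defined over $\R$. If $v = \Per(x,\al)$, then $I_x$ preserves $W_v$. A {\em plaque} is a connected local leaf in a foliation box.

\begin{lem} \label{lem:span}
Let $L \subset \Omega_0$ be a plaque with period $v$ whose projection $L' \subset \wt{S}$ contains a Hodge generic point. Then the subspaces $(I_x - I_y)W_v$, for $x,y \in L'$, span $W_v$.
\end{lem}

\begin{proof}
The $\sigma$-orthogonal complement of their span in $W_v$ is
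\[
K = \{ w \in W_v \; : \; I_x w = I_y w \text{ for all } x,y \in L' \} .
\]
This subspace is defined over $\R$. It is also preserved by each $I_x$, since for $w \in K$ we have $I_y I_x w = I_y^2 w = -w$ for all $y \in L'$. If $K \neq 0$, it therefore contains a vector $\al \neq 0$ with $I_x \al = -i\al$ for all $x \in L'$. Then $P = {\rm span}(\ol{v}_1,\dots,\ol{v}_k,\al)$ has dimension $k+1$ and lies in $E_x$ for all $x \in L'$. Lemma \ref{lem:dim} gives
\[
s - c_k = \dim L' \leq \max(0,s - c_{k+1}),
\]
which is impossible since $s > c_k$ and $c_{k+1} > c_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periods}]
Let $u \in \cI \cap W^{1,2}_{\rm loc}(M_0)$ be such that $d^c u$ is basic. We will show that $u$ is a function of the Gram matrix.

In a foliation box in $\Omega_0$, write $u = \varphi \circ \Per$ with $\varphi \in W^{1,2}_{\rm loc}$. By \eqref{eq:per},
\[
d^c u = - d\varphi \circ I_x \circ d\Per .
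\]
So for almost every $v$, the covector $d\varphi_v \circ I_x$ on $T_v Z$ is constant as $x$ ranges over the plaque with period $v$. The space $T_v Z$ contains $W_v^k$, and $d\varphi_v$ vanishes on $(I_x - I_y) W_v^k$ for all $x,y$ in this plaque. By Fubini's theorem, almost every plaque contains a Hodge generic point. Lemma \ref{lem:span} then shows that
\begin{equation} \label{eq:horizontal}
d\varphi_v(W_v^k) = 0 \quad \text{for almost every } v .
\end{equation}

The group $\Sp(H_\R)$ acts on $Z$ and preserves the smooth distribution $v \mapsto W_v^k$. By Witt's theorem, its orbits are the level sets of $G$. Fix $v$, and write $H_\R = V_\R \oplus W_\R$, where $V_\R$ is spanned by the real and imaginary parts of the $v_j$ and $W_\R = W_v \cap H_\R$. Then
\[
\mathfrak{sp}(H_\R) = \mathfrak{sp}(V_\R) \oplus \mathfrak{sp}(W_\R) \oplus \mathfrak{m},
\]
where $\mathfrak{m}$ consists of the elements that map each of $V_\R$, $W_\R$ into the other. We have $\mathfrak{m} \cdot v = W_v^k$, so the distribution is tangent to the orbits. The subspace $\mathfrak{m} + [\mathfrak{m},\mathfrak{m}]$ is a nonzero ideal in a simple Lie algebra, so it is all of $\mathfrak{sp}(H_\R)$. Thus, sections of the distribution and their brackets span the tangent spaces to the orbits.

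If two smooth vector fields annihilate a locally integrable function in the weak sense, then so does their bracket. By \eqref{eq:horizontal}, it follows that $u$ is annihilated by every smooth vector field on $\Omega_0$ tangent to the level sets of $G$. Polar decomposition gives a diffeomorphism
\[
\Omega_0 \cong (\Omega_0 \cap \Fr_k(S)) \times \mathcal{P},
\]
where $\mathcal{P}$ is the space of positive definite Hermitian $k \times k$ matrices. The level sets of $G$ are the fibers of the projection to $\mathcal{P}$, and they are connected because $\Omega_0$ is connected. Hence $u$ agrees almost everywhere with a function of $G$.

By Theorem \ref{thm:kernel}, the same is true of every function in $\cI$. Let $B \subset \Fr_k(S)$ be a measurable union of leaves. Then $(B \cap \Omega_0) \times \mathcal{P}$ is a union of leaves of $\cF$. Since $\mu \leq \om^m$ is finite, its indicator function lies in $\cI$, and so depends only on the second factor. Therefore $B$ is null or conull.
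\end{proof}

Corollary \ref{cor:pairs} follows, since $3g-3 > 2g-1 = c_2$ for $g \geq 3$, while $3g-3 = c_3$.

\section{Veech's foliation} \label{sec:veech}

Next, we deduce Theorem \ref{thm:veech} from Theorem \ref{thm:kernel}. Renumber the points so that $a_1 \neq 0$. If the $a_j$ are integers, the locus of trivial holonomy is the proper algebraic subset where $\sum a_j p_j$ is a canonical divisor. Let $M$ be a nonempty affine Zariski open subset of the level $3$ cover of $\cM_{g,n}$, disjoint from the locus of trivial holonomy. It is smooth and connected, of dimension $m = 3g-3+n > g$. It suffices to prove ergodicity on $M$. \\

\paragraph{\bf Betti coordinates.} Let $A \to M$ be the relative Jacobian. The Lie algebra of $A_x$ is $H^0(X,K_X)^*$, which integration identifies with $H_1(X;\R)$. In this section, $I_x$ denotes the resulting complex structure on $H_1(X;\R)$, and $\sigma$ is the intersection form, with the sign chosen so that $\sigma(w,I_x w) \geq 0$. Locally on $M$, we trivialize $H_1(X;\R)$ using the flat connection. A holomorphic section of $A$ then lifts to a map $b$ with values in $H_1(X;\R)$, its {\em Betti coordinate}, well-defined up to an integral constant. It satisfies
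\begin{equation} \label{eq:betti}
db \circ J = I_x \circ db .
\end{equation}
To see this, write the lifted section as $z = b' + \tau b''$, where $\tau$ is the period matrix and $b',b'' \in \R^g$. Then $db' + \tau \, db'' = dz - (d\tau) b''$ is of type $(1,0)$. In particular, $b^*\sigma$ is a closed semipositive $(1,1)$-form with kernel $\ker db$, and it is defined on all of $M$.

If $g \geq 2$, let $s_j = [(2g-2)p_j - K_X]$ and $t_j = a_j/(2g-2)$. If $g = 1$, let $s_j = [p_j - p_1]$ and $t_j = a_j$. The $s_j$ are algebraic sections of $A$. Let $b_j$ be the Betti coordinate of $s_j$, and set
\[
b = \sum_{j=1}^n t_j b_j, \qquad \beta = b^*\sigma, \qquad \beta_j = b_j^*\sigma .
\]
Since the $t_j$ are real, $b$ satisfies \eqref{eq:betti}. So $\beta$ is again a globally defined closed semipositive $(1,1)$-form with kernel $\ker db$. By Cauchy--Schwarz, $\beta \leq n \sum t_j^2 \beta_j$.

\begin{lem} \label{lem:holonomy}
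The form $\beta$ has rank $g$ everywhere on $M$, and its kernel foliation is Veech's foliation.
\end{lem}

\begin{proof}
Locally on $M$, choose a holomorphic family of nonzero holomorphic $1$-forms $\zeta$, and write the flat metric as $e^{2\psi}|\zeta|^2$. The function $\psi$ is harmonic with logarithmic singularities. Thus $\eta = 2\partial\psi$ is a meromorphic $1$-form with simple poles, purely imaginary periods, and residue divisor $\sum a_j p_j - {\rm div}(\zeta)$. Flat coordinates on $X$ are primitives of $e^{\int \eta}\zeta$, so the linear holonomy along a loop is the exponential of the period of $\eta$.

Cut $X$ open along standard loops $A_l,B_l$ that avoid the $p_j$ and the zeros of $\zeta$. For every holomorphic $1$-form $\al$, the reciprocity law reads
\[
\sum_{p} {\rm res}_p(\eta) \int^p \al = \frac{1}{2\pi i} \sum_{l=1}^g \left( \int_{A_l} \al \int_{B_l} \eta - \int_{B_l} \al \int_{A_l} \eta \right) .
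\]
For suitable lifts of the $s_j$, the left side is the value of $b$ on $\al$. Hence the coordinates of $b$ are, up to order and sign, the real numbers $\frac{1}{2\pi i}\int_{A_l}\eta$ and $\frac{1}{2\pi i}\int_{B_l}\eta$. In other words, $b$ is a local lift of the holonomy map, which is a submersion on $M$ by \cite{Vee}.
\end{proof}

\begin{lem} \label{lem:finite}
There is a complete K\"ahler form $\om$ on $M$ such that $\int_M \beta^g \wedge \om^{m-g} < \infty$.
\end{lem}

\begin{proof}
We use Tate's doubling argument. Let $L$ be a relatively very ample power of the pullback of the Poincar\'e bundle by the diagonal of $A$. It has a canonical smooth Hermitian metric, for which the algebraic isomorphism $[2]^*L \cong L^4$ is an isometry and the curvature of $s_j^*L$ is a positive multiple $c\beta_j$ of $\beta_j$; see \cite{Mok}, \cite{BHJ}. Since $M$ is affine, $L$ is generated by algebraic sections $e_0,\dots,e_r$. Let $e : A \to \PP^r$ be the associated morphism, and let $\phi = \log \sum \|e_l\|^2$. Then
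\[
c\beta_j = (e \circ s_j)^*\om_{FS} - \ddb(\phi \circ s_j) .
\]

Embed $M$ as a closed subvariety of an affine space. The function $\exp(\phi \circ [2] - 4\phi)$ can be computed from the sections $e_l$ and the isomorphism $[2]^*L \cong L^4$, without reference to the metric. It is continuous, positive, and semialgebraic. Since $A \to M$ is proper, this function and its reciprocal are bounded on $A_x$ by a polynomial in $|x|$. Therefore
\[
3 \sup_{A_x} |\phi| \leq \sup_{A_x} |\phi \circ [2] - 4\phi| \leq C \log(2 + |x|) .
\]

Choose a smooth projective compactification $\ol{M}$ with simple normal crossing boundary, such that the maps $e \circ s_j$ extend to $\ol{M}$. If $F$ is a local equation for the boundary, the estimate shows that $-\phi \circ s_j + C' \log|F|$ is locally bounded above for large $C'$. So near each boundary point, $\beta_j$ has a plurisubharmonic potential on $M$ that is bounded above. Such a potential extends across the boundary, and hence $\beta_j$ has finite mass on $\ol{M}$.

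Let $\om$ be a K\"ahler form of Poincar\'e type on $M$. It also has finite mass. By the last fact recalled in Section \ref{sec:background}, the form $(\om + \sum \beta_j)^m$ is integrable on $M$, and a multiple of it dominates $\beta^g \wedge \om^{m-g}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:veech}]
Let $u \in \cI \cap W^{1,2}_{\rm loc}(M)$ be such that $d^c u$ is basic. In a foliation box, write $u = \varphi \circ b$. On almost every plaque, $d\varphi$ is a fixed class $\xi \in H^1(X;\R)$, and by \eqref{eq:betti} the class $\xi \circ I_x$ is constant along the plaque. Then
\[
\al = \xi - i\,\xi \circ I_x
\]
is a constant cohomology class that is represented by a holomorphic $1$-form at every point of the plaque. We claim that $\al = 0$.

Suppose not, and fix $x = (X,p_1,\dots,p_n)$ in the plaque. Let $\kappa : T_x M \to H^1(X,T_X)$ be the Kodaira--Spencer map of the unpointed curve, which is surjective. By Griffiths' formula for the derivative of the period map, $T_x\cF$ lies in the kernel of
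\[
\Lambda : T_x M \to H^1(X,\cO_X), \qquad \Lambda(w) = \kappa(w) \cup \al .
\]
Cup product with $\al$ is Serre dual to the injective map $H^0(X,K_X) \to H^0(X,K_X^2)$ given by multiplication by $\al$. So $\Lambda$ is surjective, and its kernel has codimension $g$. Since $T_x\cF$ also has codimension $g$, we get $T_x\cF = \ker \Lambda$.

Now let $w$ be a tangent vector that moves $p_1$ with nonzero velocity, keeping $X$ and the other points fixed. Then $\kappa(w) = 0$, so $w \in T_x\cF = \ker db$. On the other hand, $db(w)$ is $a_1$ times the derivative of the Abel--Jacobi map at $p_1$, which is nonzero because $K_X$ has no base points. This contradiction proves the claim.

Thus $du = 0$ almost everywhere, and $u$ is constant. By Theorem \ref{thm:kernel}, every function in $\cI$ is constant. By Lemma \ref{lem:finite}, $\cI$ contains the indicator function of every measurable union of leaves.
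\end{proof}

\section{Background on K\"ahler metrics} \label{sec:background}

We record the standard facts used in the other sections. Let $(M,\om)$ be a K\"ahler manifold of dimension $m \geq 2$. In coordinates where $\om = i\sum dz_j \wedge d\ol{z}_j$ at a point, a real $(1,1)$-form $\gamma = i \sum \gamma_{jl} \, dz_j \wedge d\ol{z}_l$ has trace $\tr_\om \gamma = \sum \gamma_{jj}$ and norm $|\gamma|^2 = \sum |\gamma_{jl}|^2$. The operator
\[
\Delta u = \tr_\om \ddb u
\]
is a positive multiple of the Laplace--Beltrami operator. Diagonalizing $\gamma$ shows that
\[
m(m-1)\, \gamma^2 \wedge \om^{m-2} = \left( (\tr_\om \gamma)^2 - |\gamma|^2 \right) \om^m .
\]
If $\gamma = \ddb u$ for a real function $u \in C_c^\infty(M)$, the left side integrates to zero by Stokes' theorem. So $\|\ddb u\| = \|\Delta u\|$, where the norms are $L^2$ norms for any constant multiple of $\om^m$. Integrating by parts, we get
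\begin{align}
\langle u, u - \Delta u \rangle &= \|u\|^2 + \|\partial u\|^2, \label{eq:first} \\
\|u - \Delta u\|^2 &= \|u\|^2 + 2\|\partial u\|^2 + \|\ddb u\|^2 . \label{eq:second}
\end{align}

If $\om$ is complete, then $\Delta$ is essentially self-adjoint on $C_c^\infty(M)$; see \cite{Str}. Equivalently, $(1-\Delta) C_c^\infty(M)$ is dense in $L^2(M,\om^m)$.

Suppose now that $M$ is the complement of a simple normal crossing divisor in a smooth projective variety $\ol{M}$. A semipositive $(1,1)$-form on $M$ has {\em finite mass} if its coefficients are locally integrable on $\ol{M}$. There is a K\"ahler form of {\em Poincar\'e type} on $M$, meaning that near the boundary it is comparable to the product of the hyperbolic metrics on $(\mathbb{D}^*)^r \times \mathbb{D}^{m-r}$. Such a form is complete, and it has finite volume and finite mass; see Section 3 in \cite{Zuc}. By the Schwarz lemma, the period map of a polarized family of abelian varieties over $M$ has bounded derivative for this metric; see Section 3 in \cite{Sch}.

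Finally, if $\gamma$ is a smooth closed semipositive $(1,1)$-form of finite mass on $M$, then $\int_M \gamma^m < \infty$. Indeed, $\gamma$ extends by zero to a closed positive current on $\ol{M}$ by the Skoda--El Mir theorem. Non-pluripolar products of such currents on a compact K\"ahler manifold have finite mass by Proposition 1.6 in \cite{BEGZ}, and on $M$ they agree with the usual products.

\section{Kernel foliations} \label{sec:kernel}

It remains to prove Theorem \ref{thm:kernel}. We use the notation $M$, $\om$, $\beta$, $q$, $M_0$, $\cF$, $\mu$, $\cI$ from the introduction. A function or form on $M_0$ with locally integrable coefficients is basic if and only if it is annihilated, in the weak sense, by the contraction $\iota_V$ and the Lie derivative $\mathcal{L}_V$ for all smooth vector fields $V$ tangent to $\cF$. In particular, $\beta$ is basic.

Over $M_0$, write $TM = T\cF \oplus Q$, where $Q$ is the orthogonal complement for $\om$. For a smooth function $u$, let $\Delta_\cF u$ be the trace with respect to $\om$ of the restriction of $\ddb u$ to $T\cF$. Diagonalizing $\beta$ and $\om$ simultaneously gives
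\begin{equation} \label{eq:leafwise}
(\Delta_\cF u) \, \mu = (m-q) \, \ddb u \wedge \beta^q \wedge \om^{m-q-1} .
\end{equation}
In the next lemma, the support of $u$ is allowed to meet the set where the rank of $\beta$ drops.

\begin{lem} \label{lem:closed}
If $f \in \cI$ and $u \in C_c^\infty(M)$, then $\int_{M_0} f \, (\Delta_\cF u) \, \mu = 0$.
\end{lem}

\begin{proof}
The function $\Delta_\cF u$ is bounded and supported on a set of finite measure. Truncating $f$ and using dominated convergence, we may assume that $f$ is bounded. By \eqref{eq:leafwise}, it is enough to show that $f\beta^q$, extended by zero, is a closed current on $M$. It is closed on $M_0$, since in a foliation box it is pulled back from a form of top degree on the transversal.

Let $\rho = \mu/\om^m$. This is a smooth nonnegative function on $M$, it is positive exactly on $M_0$, and $|\beta^q| \leq C\rho$. Choose a smooth function $\chi : \R \to [0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\delta > 0$, the current $\chi(\rho/\delta) f\beta^q$ is supported in $M_0$, and
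\[
d\left( \chi(\rho/\delta) f \beta^q \right) = \delta^{-1} \chi'(\rho/\delta) f \, d\rho \wedge \beta^q .
\]
The right side vanishes outside $\{\delta \leq \rho \leq 2\delta\}$, and it is bounded by a constant times $|d\rho|$, uniformly in $\delta$. So it tends to zero in $L^1_{\rm loc}(M)$ as $\delta \to 0$. Since $\chi(\rho/\delta) f\beta^q \to f\beta^q$ in $L^1_{\rm loc}(M)$, the limit is closed.
\end{proof}

\paragraph{\bf Shrinking the leaves.} For $0 < \eps \leq 1$, the form $\om_\eps = \beta + \eps\om$ is a complete K\"ahler form on $M$. Let $\Delta_\eps$ be its Laplacian, and normalize its volume form by
\[
\nu_\eps = \binom{m}{q}^{-1} \eps^{q-m} \, \om_\eps^m = \mu + \binom{m}{q}^{-1} \sum_{l < q} \binom{m}{l} \eps^{q-l} \, \beta^l \wedge \om^{m-l} .
\]
Then $\nu_\eps \geq \mu$, and $\nu_\eps/\mu \to 1$ uniformly on compact subsets of $M_0$.

The splitting $T\cF \oplus Q$ is orthogonal for every $\om_\eps$, and $\om_\eps = \eps\om$ on $T\cF$. So on $M_0$ we have
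\begin{equation} \label{eq:split}
\Delta_\eps = \eps^{-1} \Delta_\cF + T_\eps,
\end{equation}
where $T_\eps u$ is the trace with respect to $\om_\eps$ of the restriction of $\ddb u$ to $Q$. Since $\beta$ is positive definite on $Q$, the coefficients of the differential operator $T_\eps$ converge in $C^\infty_{\rm loc}(M_0)$ as $\eps \to 0$. Let $T_0$ be the limit.

Write $|\cdot|_\eps$ for pointwise norms with respect to $\om_\eps$. For a real function $u$, Cauchy--Schwarz gives
\begin{equation} \label{eq:trace}
|T_\eps u|^2 \leq q \, |\ddb u|_\eps^2
\end{equation}
everywhere on $M_0$. Fix a compact set $K \subset M_0$ and a smooth vector field $V$ tangent to $\cF$. On $K$, we have $\om_\eps \leq C\om$ and $|V|_\eps^2 \leq C\eps$. Hence, on $K$,
\begin{equation} \label{eq:local}
|du|_\om^2 \leq C |\partial u|_\eps^2, \qquad |Vu|^2 \leq C\eps \, |\partial u|_\eps^2, \qquad |\iota_V \ddb u|_\om^2 \leq C\eps \, |\ddb u|_\eps^2,
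\end{equation}
with constants independent of $\eps$ and $u$.

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
Let $\cI_0$ be the space of functions $u \in \cI \cap W^{1,2}_{\rm loc}(M_0)$ such that $d^c u$ is basic. Suppose $f \in \cI$ is orthogonal to $\cI_0$. We must show that $f = 0$.

Choose real functions $f_j \in C_c^\infty(M_0)$ converging to $f$ in $L^2(\mu)$. Choose $\eps_j \to 0$ so that $\nu_{\eps_j} \leq (1+1/j)\mu$ on the support of $f_j$. We write $\|\cdot\|_j$ and $\langle \cdot,\cdot \rangle_j$ for the $L^2$ norms and inner products defined by $\om_{\eps_j}$ and $\nu_{\eps_j}$. Since $\om_{\eps_j}$ is complete, there are real functions $u_j \in C_c^\infty(M)$ such that
\begin{equation} \label{eq:resolvent}
u_j - \Delta_{\eps_j} u_j = f_j + r_j, \qquad \|r_j\|_j \leq 1/j .
\end{equation}
The norms $\|f_j + r_j\|_j$ are bounded, so \eqref{eq:second} gives
\begin{equation} \label{eq:bound}
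\|u_j\|_j^2 + 2\|\partial u_j\|_j^2 + \|\ddb u_j\|_j^2 \leq C .
\end{equation}
By \eqref{eq:trace} and the inequality $\nu_{\eps_j} \geq \mu$, both $u_j$ and $T_{\eps_j}u_j$ are bounded in $L^2(\mu)$. After passing to a subsequence, they converge weakly in $L^2(\mu)$ to functions $u$ and $w$. Since the coefficients of $T_{\eps_j}$ converge smoothly, $w = T_0 u$ as distributions on $M_0$.

First, we show that $u \in \cI_0$. By \eqref{eq:local} and \eqref{eq:bound}, the sequence $u_j$ is bounded in $W^{1,2}$ on compact subsets of $M_0$, so $u \in W^{1,2}_{\rm loc}(M_0)$. The same inequalities show that for $V$ tangent to $\cF$, both $Vu_j$ and $\iota_V \ddb u_j$ tend to zero in $L^2_{\rm loc}(M_0)$. Thus
\[
Vu = 0, \qquad \iota_V dd^c u = 0
\]
in the weak sense. The first equation says that $u$ is basic. Since $T\cF$ is preserved by $J$, it also gives $\iota_V d^c u = 0$. Then $\mathcal{L}_V d^c u = 0$ by Cartan's formula, so $d^c u$ is basic.

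Next, we show that $u = 0$. By \eqref{eq:first} and \eqref{eq:resolvent},
\[
\|u_j\|_{L^2(\mu)}^2 \leq \|u_j\|_j^2 \leq \langle u_j, f_j + r_j \rangle_j = \langle u_j, f_j \rangle_{L^2(\mu)} + O(1/j),
\]
where the last step uses the choice of $\eps_j$. In the limit, $\|u\|_{L^2(\mu)}^2 \leq \langle u,f \rangle_{L^2(\mu)}$. The right side vanishes because $u \in \cI_0$. Hence $u = 0$, and so $w = T_0 u = 0$.

Lastly, we pair \eqref{eq:resolvent} with $f$ in $L^2(\mu)$. By \eqref{eq:split} and Lemma \ref{lem:closed}, the term containing $\eps_j^{-1}$ drops out, and we are left with
\[
\langle u_j, f \rangle_{L^2(\mu)} - \langle T_{\eps_j} u_j, f \rangle_{L^2(\mu)} = \langle f_j + r_j, f \rangle_{L^2(\mu)} .
\]
The left side converges to $\langle u - w, f \rangle_{L^2(\mu)} = 0$, and the right side converges to $\|f\|_{L^2(\mu)}^2$. Therefore $f = 0$.
\end{proof}

\begin{rmk}
Theorem \ref{thm:kernel} does not give ergodicity by itself. If $\cF$ is holomorphic, for instance a linear foliation of a complex torus, then $d^c u$ is basic whenever $u$ is. The variation of the transverse complex structure along the leaves is what makes the conclusion restrictive. Also, Theorems \ref{thm:periods} and \ref{thm:veech} imply that almost every leaf is dense in the ergodic cases, but our method does not describe the closures of the remaining leaves.
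\end{rmk}

\end{document}
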